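\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,longtable}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\Hn}{\mathcal H^{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{The sharp threshold between balls and shells for an isoperimetric problem with Wasserstein penalty term in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem
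\[\min\{P(E)+\lambda W_p(E,F):\ E,F\subseteq\R^d,\ |E\cap F|=0,\ |E|=|F|=1\}\]
of Buttazzo, Carlier and Laborde, where $P$ is the perimeter and $W_p$ is the $p$-Wasserstein distance. Balls are known to be the minimizers when $\lambda$ is below an unspecified constant. For every $p\ge1$ and all large $d$, we find the exact value $\lambda_*$ at which they stop being minimizers, and we show that a concentric spherical cavity of definite radius appears there. For $p=1$, $\lambda_*$ tends to $(3+2\sqrt2)\pi e$ as $d\to\infty$. A main step is a proof of the quantitative isoperimetric inequality with the optimal dependence on the dimension.
\end{abstract}

\section{Introduction}

Let $p\ge1$ and $\lambda>0$. This paper is about the shape of the solutions of
\begin{equation}\label{eq:main}
\min\{P(E)+\lambda W_p(E,F):\ E,F\subseteq\R^d,\ |E\cap F|=0,\ |E|=|F|=1\},
\end{equation}
where a set is identified with the restriction of Lebesgue measure to it. We write $\W_p(E)$ for the minimum of $W_p(E,F)$ over the admissible sets $F$.

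The energy comes from the model of lipid bilayers of Peletier and R\"oger \cite{PR,LPR}, and problem \eqref{eq:main} was posed in \cite{BCL}. Its two terms are in direct competition: at given volume, balls minimize $P$ and maximize $\W_p$ \cite{BCT,CGM}. The following is known.
\begin{itemize}
\item Minimizers exist for $d\le2$ \cite{BCL}. Xia and Zhou \cite{XZ} obtained them for small $\lambda$ when $\frac1p+\frac2d>1$.
\item Minimizers exist for all $d$, $p$ and $\lambda$, by work of Novack, Topaloglu and Venkatraman \cite{NTV} and of Candau-Tilh and Goldman \cite{CG}.
\item For $\lambda$ below a constant $\lambda_0(d,p)$, the minimizers are balls \cite{CG}.
\end{itemize}
The last result is perturbative. It does not say when balls stop being minimizers or what replaces them, and we know of no answer to these questions for any $d\ge3$. We answer them in all large dimensions.

By a \emph{spherical shell} we mean the region between two concentric spheres. Let $B^1$ be a ball of volume one, and set
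\begin{equation}\label{eq:lstar}
\lambda_*=\lambda_*(d,p):=\inf_S\frac{P(S)-P(B^1)}{\W_p(B^1)-\W_p(S)}.
\end{equation}
Here $S$ runs over the spherical shells of volume one that have a cavity of volume at most one and satisfy $\W_p(S)<\W_p(B^1)$. This is a minimization in one real variable, and Section \ref{sec:W} gives the optimal transport for shells explicitly. Define also
\[c_p:=\int_0^1\log^p\Big(1+\frac1y\Big)dy,\qquad \kappa_p:=\min_{0<r<1}\frac{1+r}{2r(1-r)^p}.\]
The last minimum is attained only at the positive root $r_p$ of $pr^2+(p+1)r=1$.

\begin{theorem}\label{thm:main}
Let $p\ge1$ and $\Lambda>0$. There is $d_0=d_0(p,\Lambda)$ such that the following holds for $d\ge d_0$.
\begin{enumerate}
\item[(a)] If $0<\lambda\le\Lambda d^{1-p}$, then \eqref{eq:main} has minimizers, and in each of them $E$ is a ball or a spherical shell.
\item[(b)] For $\lambda<\lambda_*$ the only minimizers are balls. For $\lambda=\lambda_*$ both balls and a spherical shell are minimizers. For $\lambda>\lambda_*$ no ball is a minimizer.
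\end{enumerate}
Moreover,
\[\lim_{d\to\infty}d^{p-1}\lambda_*(d,p)=2\pi e\,p\,c_p^{1-1/p}\kappa_p,\]
and the ratio of the two radii of the minimizing shells at $\lambda=\lambda_*$ tends to $r_p$.
\end{theorem}

Since $\Lambda$ is arbitrary, part (a) reaches any fixed multiple of the threshold. For $p=1$ we get $\lambda_*\to(3+2\sqrt2)\pi e$ and $r_1=\sqrt2-1$. Part (b) also identifies the best constant in the reverse of the inequality of \cite{BCT,CGM}:
\[0\le\W_p(B^1)-\W_p(E)\le\lambda_*^{-1}\big(P(E)-P(B^1)\big)\qquad\text{whenever }|E|=1.\]

The proof needs a stability estimate for the isoperimetric inequality that does not deteriorate with $d$. Let $\alpha(E)$ be the Fraenkel asymmetry and $D(E)$ the isoperimetric deficit. The inequality $\alpha^2\le C(d)D$ is due to Fusco, Maggi and Pratelli \cite{FuMP}. Figalli, Maggi and Pratelli \cite{FiMP} proved it with a constant that grows like a high power of $d$, which is too large for us.

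\begin{theorem}\label{thm:iso}
There is an absolute constant $C$ such that $\alpha(E)^2\le C\,d\,D(E)$ for every $d\ge2$ and every $E\subseteq\R^d$ of finite perimeter with $0<|E|<\infty$.
\end{theorem}

The factor $d$ is optimal, because two distant equal balls have $\alpha=1$ and $D=2^{1/d}-1\le1/d$.

The main difficulty in Theorem \ref{thm:main} is that the optimal cavity has exponentially small relative volume. Every error term must therefore be absorbed exactly, and none can be discarded for being small. We proceed as follows.
\begin{itemize}
\item \textbf{Separating the two interfaces.} We allow mass to stay in place at a price $L$. The resulting gain $\Pi_L$ is subadditive when a set is written as a body minus a cavity, and it is additive on shells for the right $L$ (Lemmas \ref{lem:split} and \ref{lem:shell}).
\item \textbf{Stability independent of the dimension.} Proposition \ref{prop:local} describes a set near a ball along the rays from its center, with errors bounded by the excess of perimeter. It implies Theorem \ref{thm:iso}.
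\item \textbf{Filling the cavity.} We bend the Kantorovich potentials of the ball so that they follow the outer boundary. This shows that the outer boundary may be replaced by a sphere (Theorem \ref{thm:fill}). A second use of the same theorem shows that the cavity is round.
\end{itemize}

\begin{remark}
Several ideas come from earlier work. Testing the dual problem with the potentials of the ball is from \cite{CG}. The expansion in spherical harmonics goes back to Fuglede \cite{Fug}, and identity \eqref{eq:FJ} is from Fusco and Julin \cite{FJ}. The plan of Section \ref{sec:iso} is modeled on the dimensionally sharp stability theorem for the Sobolev inequality of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. As there, the large part of a perturbation is controlled by the inequality itself, and a continuous rearrangement turns a local estimate into a global one.
\end{remark}

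\begin{remark}
We do not compute $d_0$. The theorem says nothing about $d=3$, and it does not identify the minimizers when $\lambda/\lambda_*$ is large compared with every constant allowed by $d$.
\end{remark}

Sections \ref{sec:not} and \ref{sec:pre} contain notation, known facts and a rescaled form of the problem. Section \ref{sec:W} treats balls and shells, and Section \ref{sec:iso} proves Theorem \ref{thm:iso}. The filling theorem is in Section \ref{sec:fill}. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:min}.

\section{Notations}\label{sec:not}

\begin{longtable}{l|l}
$n$ & $d-1$.\\
$B_r(z)$, $B_r$, $B$ & Open balls, with $B_r=B_r(0)$ and $B=B_1$.\\
$\omega$, $\ell_d$ & $\omega=|B|$ and $\ell_d=\omega^{-1/d}$, so that $\ell_d^2\sim d/(2\pi e)$.\\
$\Sp$ & The unit sphere with the measure $\Hn$; $|\Sp|=d\omega$.\\
$x=r\theta$ & Polar coordinates, with $\theta\in\Sp$.\\
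$\|\cdot\|$ & The norm of $L^2(\Sp)$.\\
$\rad(E)$ & The radius of a ball of volume $|E|$.\\
$\D(E)$ & The excess of perimeter $P(E)-P(B_{\rad(E)})$.\\
$D(E)$ & The deficit $\D(E)/P(B_{\rad(E)})$.\\
$\alpha(E)$ & The asymmetry $\min_z|E\triangle B_{\rad(E)}(z)|/|E|$.\\
$S_r$ & $B_a\setminus B_r$ with $a^d=1+r^d$, for $0\le r\le1$; $S_0=B$.\\
\end{longtable}

Sets are identified up to null sets. Constants $C$ and $O(\cdot)$ never depend on $d$. They are absolute in Section \ref{sec:iso} and depend only on $p$ elsewhere, unless we say otherwise. The symbol $o(1)$ refers to $d\to\infty$ with the other parameters fixed, uniformly over the sets considered.

\section{Preliminaries}\label{sec:pre}

\subsection{Sets of finite perimeter}

Let $E$ have finite perimeter and positive finite volume, and let $\nu$ be its outer normal. We use the following standard facts \cite{AFP,Mag}. First,
\begin{equation}\label{eq:basic}
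P(E)\ge\frac{d|E|}{\rad(E)},\qquad \int_{\partial^*E}\theta\cdot\nu\,d\Hn=\int_E\frac nr\,dx,
\end{equation}
and equality holds in the inequality only for balls. For a.e.\ $R>0$,
\begin{equation}\label{eq:cut}
P(E\cup B_R)+P(B_R\setminus E)=P(E)+2\Hn(\partial B_R\setminus E).
\end{equation}
For a.e.\ $\theta$, the slice $E_\theta=\{r>0:r\theta\in E\}$ is a locally finite union of separated intervals in $(0,\infty)$. For Borel $\zeta\ge0$,
\begin{equation}\label{eq:slice}
\int_{\partial^*E}\zeta\,(\theta\cdot\nu)_-\,d\Hn=\int_\Sp\ \sum_{r\text{ left endpoint of }E_\theta}\zeta(r\theta)\,r^n\,d\theta.
\end{equation}
The same formula holds with $(\theta\cdot\nu)_+$ and right endpoints.

Let $H$ be a half-space, and let $E'$ be the reflection of $E$ in $\partial H$. The \emph{polarization} $E^H=((E\cup E')\cap H)\cup(E\cap E')$ has the volume of $E$, and $P(E^H)\le P(E)$. A suitable sequence of iterated polarizations of $E$ converges in $L^1$ to a ball \cite{BS,VS}.

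Let $\gamma_s$ be the Gaussian density with covariance $s^2\mathrm{Id}$, and let $\Phi$ be the standard normal distribution function. Put $U=-s\Phi^{-1}(\one_E*\gamma_s)$. Then $U$ is $1$-Lipschitz \cite{BL}, and
\begin{equation}\label{eq:gauss}
\int_{\R^d}\frac1s\Phi'\Big(\frac Us\Big)dx\le P(E),\qquad \int_{\R^d}|\one_E*\gamma_s-\one_E|\,dx\le sP(E).
\end{equation}
The first bound is the Gaussian isoperimetric inequality for $\gamma_s(x-\cdot)$, integrated in $x$.

The operator $-\Delta$ on $\Sp$ has eigenvalues $\mu_l=l(l+d-2)$. Their multiplicities $N_l$ satisfy $\sum_l N_lz^l=(1+z)(1-z)^{-n}$. We write $u_l$ for the component of $u$ in the $l$-th eigenspace. The heat semigroup satisfies \cite{BGL,MW}
\begin{equation}\label{eq:heat}
\|\nabla e^{t\Delta}u\|_\infty\le(2t)^{-1/2}\|u\|_\infty,\qquad \|e^{t\Delta}u\|_{L^q}\le\|u\|_{L^2}\quad\text{for }q=1+e^{2nt},
\end{equation}
where the second bound is for the normalized measure.

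\subsection{Optimal transport theory}

A \emph{partial plan} from $E$ is a measure $\gamma\ge0$ on $\R^d\times\R^d$ whose marginals satisfy $\gamma_1\le\one_E$ and $\gamma_2\le\one_{E^c}$. It is \emph{full} if $\gamma_1=\one_E$. Let $\T(E)$ be the infimum of $\int|x-y|^pd\gamma$ over full plans. For $|E|<\infty$ this infimum is attained and equals $\W_p(E)^p$. Also, $\T$ is continuous under $L^1$ convergence. See \cite[Proposition 2.1 and Lemma 2.4]{CG}.

For $L>0$ define, with the supremum taken over partial plans,
\[\Pi_L(E):=\sup_\gamma\int(L-|x-y|^p)\,d\gamma,\qquad \T_L(E):=L|E|-\Pi_L(E).\]
Thus $\T_L$ is the optimal cost when each unit of mass may instead stay in place at the price $L$. It is nondecreasing in $L$, and $0\le\T_L\le\T=:\T_\infty$. Scaling gives
\begin{equation}\label{eq:scale}
\T_L(aE)=a^{d+p}\T_{L/a^p}(E),\qquad\text{hence}\quad\T_L(aE)\ge\T_L(E)\ \text{ for }a\ge1.
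\end{equation}

A pair of Borel functions $(f,g)$ is \emph{$L$-admissible} if $0\le f\le L$, $0\le g\in L^1$, and $f(x)-g(y)\le|x-y|^p$ for all $x,y$. Its value on a set $G$ is
\[\Val(f,g;G):=\int_Gf-\int_{G^c}g.\]

\begin{lemma}\label{lem:split}
Let $K\subseteq G$, and let $(f,g)$ be $L$-admissible. Let $\gamma$ be a partial plan from $G\setminus K$, and let $\gamma'$ be its restriction to $\R^d\times K$. Then
\begin{multline}\label{eq:split}
\int(L-|x-y|^p)\,d\gamma\le L|G|-\Val(f,g;G)+\int(L-|x-y|^p)\,d\gamma'\\
-\int_K(L-f)-\int(L-f)\,d\gamma'_1,
\end{multline}
and $\int(L-|x-y|^p)\,d\gamma'\le\Pi_L(K)$. In particular, $\Val(f,g;G)\le\T_L(G)$.
\end{lemma}

\begin{proof}
Integrate $L-|x-y|^p\le(L-f(x))+g(y)$ against $\gamma-\gamma'$. The marginals of this measure are at most $\one_G-\one_K-\gamma'_1$ and $\one_{G^c}$, which gives \eqref{eq:split}. Exchanging $x$ and $y$ turns $\gamma'$ into a partial plan from $K$. For the last claim take $K=\emptyset$.
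\end{proof}

\subsection{Equivalent formulation of problem \eqref{eq:main}}

Dilating by $1/\ell_d$ turns \eqref{eq:main} into the minimization of
\begin{equation}\label{eq:resc}
\mathcal E(E):=P(E)+\lambda\ell_d^2\,\omega\,\big(\T(E)/\omega\big)^{1/p}\qquad\text{among sets with }|E|=\omega.
\end{equation}
It is easier to work with the energies
\[J_\kappa:=P+\kappa\T,\qquad I_L:=P-\kappa\Pi_L.\]
Theorem \ref{thm:main} will follow from the next statement and the concavity of $t\mapsto t^{1/p}$.

\begin{theorem}\label{thm:J}
Let $p\ge1$ and $\Lambda\ge1$. For all large $d$ and all $0<\kappa\le\Lambda d$, every set $E$ with $|E|=\omega$ and $J_\kappa(E)\le\min_{0\le r\le1}J_\kappa(S_r)$ is a translate of some $S_r$.
\end{theorem}

\section{The Wasserstein functional on balls and shells}\label{sec:W}

\begin{lemma}\label{lem:ball}
For each $L>0$ there are $s=s(L)\in[0,1)$ and nonincreasing $p$-Lipschitz functions $\psi,\varphi:[0,\infty)\to[0,\infty)$ with the following properties, where $\rho=(2-s^d)^{1/d}\le1+1/d$.
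\begin{enumerate}
\item[(a)] $\psi\le L$, and $\psi(r)-\varphi(t)\le|r-t|^p$ for all $r,t\ge0$.
\item[(b)] $\psi(1)\le1/d$, $\varphi(1)\le p/d$, and $\{\varphi>0\}=[0,\rho)$.
\item[(c)] The radial map $T(r)=(r^d+1-s^d)^{1/d}$ from $B\setminus B_s$ onto $B_\rho\setminus B$ is optimal for $\T_L(B)$, and $\T_L(B)=\Val(\psi(|\cdot|),\varphi(|\cdot|);B)$.
\item[(d)] The function $s(L)$ is continuous and nonincreasing. It tends to $1$ as $L\to0$ and vanishes for large $L$. If $s>0$, then $\{\psi=L\}=[0,s]$ and $(1-s)^p\le L\le(\rho-s)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $s\in[0,1)$, define for $r\in[s,1]$
\[\psi(r)=(\rho-1)^p+\int_r^1p\,(T(t)-t)^{p-1}dt,\qquad \varphi(T(r))=\psi(r)-(T(r)-r)^p.\]
Then $\varphi(\rho)=0$ and $\varphi'(T(r))=\psi'(r)=-p(T(r)-r)^{p-1}\in[-p,0)$. Since $T'(r)\le r^n$, we get $\varphi(1)\le p/d$. The function $r\mapsto\psi(r)-(T(r_0)-r)^p$ is maximal at $r_0$, because $T$ is increasing. This proves the inequality in (a) on $[s,1]\times[1,\rho]$.

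Extend $\psi$ by a constant on $[0,s]$, and by $(\psi(1)-p(r-1))_+$ for $r>1$. Extend $\varphi$ by $0$ for $t>\rho$, and by $\varphi(1)+p(1-t)$ for $t<1$. The inequality persists, since $t\mapsto t^p$ is increasing and $p$-Lipschitz on $[0,1]$.

The number $\psi(s)$ is a continuous, strictly decreasing function of $s$, and it tends to $0$ as $s\to1$. Choose $s$ with $\psi(s)=L$ if possible, and take $s=0$ otherwise. The value of the pair on $B$ is the cost of $T$ plus $L|B_s|$, so (c) follows from Lemma \ref{lem:split}. The bounds in (d) come from $\psi(s)=(1-s)^p+\varphi(1)$ and from (a) with $t=\rho$.
\end{proof}

For large $L$ the whole ball is moved. By dominated convergence,
\begin{equation}\label{eq:TB}
\T(B)=\omega\int_0^1\big((1+y)^{1/d}-y^{1/d}\big)^pdy=(c_p+o(1))\,\omega\,d^{-p}.
\end{equation}

\begin{lemma}\label{lem:shell}
Let $0<r\le1$ and $a^d=1+r^d$. There is $L=L(r)=(1-r)^p+O(1/d)$ such that
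\begin{align}
\T(S_r)&=L\omega-\Pi_L(B_a)-\Pi_L(B_r),\label{eq:sh1}\\
\T_L(B_a)&=\T(B)+O(|B_r|/d),\label{eq:sh2}\\
\T(S_r)&=\T(B)-2|B_r|\big((1-r)^p+O(1/d)\big).\label{eq:sh3}
\end{align}
If $B_r(z)\subseteq B_a$ and $z\ne0$, then $\T(B_a\setminus B_r(z))>\T(S_r)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:ball}, rescaled, to $B_a$ and to $B_r$. The optimal plan for $\T_L(B_a)$ moves a layer $B_a\setminus B_s$ outward. The one for $\T_L(B_r)$ fills a layer $B_{s'}\setminus B_r$, with $s'\le2^{1/d}r$. As $L$ grows, $s$ decreases continuously from $a$ to $0$, and $s'$ increases continuously from $r$. Fix $L$ with $s=s'$. Lemma \ref{lem:ball}(d) gives $(a-s)^p\le L\le(2^{1/d}a-s)^p$, so $L=(1-r)^p+O(1/d)$.

The first plan and the reverse of the second together form a full plan from $S_r$. Its cost is the right side of \eqref{eq:sh1}. Lemma \ref{lem:split}, applied with the potentials of $B_a$, shows that no full plan costs less.

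We can complete the first plan by sending $B_s$ radially to the next free layer. Hence
\[0\le\T(B_a)-\T_L(B_a)\le\int_{B_s}\big((2^{1/d}a-|x|)^p-(a-s)^p\big)dx\le C|B_r|/d.\]
Also $\T(B_a)-\T(B)=(a^{d+p}-1)\T(B)=O(|B_r|/d)$. This proves \eqref{eq:sh2}. Now \eqref{eq:sh1} reads $\T(S_r)=\T_L(B_a)+\T_L(B_r)-2L|B_r|$, and $0\le\T_L(B_r)\le C|B_r|/d$. This proves \eqref{eq:sh3}.

Finally, let $K=B_r(z)\subseteq B_a$ satisfy $\T(B_a\setminus K)\le\T(S_r)$. Take an optimal full plan $\gamma$ from $B_a\setminus K$, and use \eqref{eq:split} with the potentials of $B_a$. By \eqref{eq:sh1}, the last two terms of \eqref{eq:split} vanish and the reverse of $\gamma'$ is optimal for $\Pi_L(K)$. The first fact means that $K$ and $\gamma_1'$ are concentrated on $\{f=L\}=\overline{B_s}$. The second forces $\gamma'_1$ to be Lebesgue measure wherever the potential $g$ of $K$ is positive outside $K$, that is, on $B_s(z)\setminus K$. Thus $B_s(z)\subseteq\overline{B_s}$, and $z=0$.
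\end{proof}

We have $P(S_r)-P(B)=d|B_r|(1+1/r+O(1/d))$. So for $\kappa\le\Lambda d$,
\begin{equation}\label{eq:Gamma}
J_\kappa(S_r)-J_\kappa(B)=d|B_r|\big(\Gamma(r)+O(1/d)\big),\qquad \Gamma(r):=1+\frac1r-\frac{2\kappa}d(1-r)^p,
\end{equation}
where the constant also depends on $\Lambda$.

For $p=1$ we need a rough bound showing that a set of small deficit costs almost as much as the ball. Note that $c_1=2\log2$.

\begin{lemma}\label{lem:rough}
Let $p=1$ and $L>0$. If $E_d\subseteq\R^d$, $|E_d|=\omega$ and $D(E_d)\to0$, then $\liminf_{d\to\infty}d\,\T_L(E_d)/\omega\ge2\log2$.
\end{lemma}

\begin{proof}
Fix $\beta\in(0,1)$, and let $\phi(y)=\beta^{-1}\Phi'(y/\beta)$. Take $s=\beta/d$ in \eqref{eq:gauss}, and set $Y=dU$ and $M_d(y)=|\{Y\le y\}|/\omega$. Then $\one_{E_d}*\gamma_s=\int_Y^\infty\phi$. This identity and \eqref{eq:gauss} give
\[\int M_d\,\phi\,dy=1,\qquad \int\frac y{\beta^2}M_d\,\phi\,dy=\int\phi\,dM_d\le1+o(1).\]
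The first relation implies $M_d(y)\le1/\Phi(-y/\beta)$. The second then shows that the probability measures $M_d\,\phi\,dy$ are tight. Since $Y$ is $d$-Lipschitz, the Brunn--Minkowski inequality gives $dM_d\ge M_d^{1-1/d}dy$.

Any subsequential limit $M$ of the monotone functions $M_d$ therefore satisfies $dM\ge M\,dy$ and $\int\phi\,dM\le1=\int\phi M\,dy$. Hence $dM=M\,dy$, and $M(y)=e^{y-\beta^2/2}$.

Fix $A>1$ and let $f=d^{-1}\min\{A,(\log2-Y)_+\}$. The pair $(f,f)$ is $L$-admissible for large $d$. By \eqref{eq:gauss}, $|E_d\triangle\{Y\le0\}|\le2sP(E_d)\le3\beta\omega$. So the lower limit in the statement is at least
\[e^{-\beta^2/2}\Big(\int_{-\infty}^0\min\{A,\log2-y\}\,e^y\,dy-\int_0^{\log2}(\log2-y)\,e^y\,dy\Big)-6A\beta.\]
Letting $\beta\to0$ and then $A\to\infty$ gives $(1+\log2)-(1-\log2)$.
\end{proof}

\section{The quantitative isoperimetric inequality in high dimensions}\label{sec:iso}

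In this section we prove Theorem \ref{thm:iso}, together with a finer local statement. Let $|G|=\omega$, $0<\sigma\le1/100$ and $h=\sigma/d$. Define
\[u(\theta):=\int_{1-h}^{1+h}(\one_G-\one_B)(r\theta)\,r^n\,dr,\qquad V:=|B_{1-h}\setminus G|+|G\setminus B_{1+h}|.\]
Then $|u|\le2h$, and $u_0$ is the mean value of $u$.

Let $Z$ be the set of directions $\theta$ for which $G_\theta\cap(1-h,1+h)$ is not of the form $(1-h,1+t)$ with $|t|<h$. For $\theta\notin Z$, let $r_\theta$ be the essential supremum of $(0,1-h)\setminus G_\theta$, with $r_\theta=0$ if this set is null. If $r_\theta>0$, it is a left endpoint of $G_\theta$.

\begin{proposition}\label{prop:local}
There is an absolute constant $C_0$ with the following property. Given $0<\sigma\le1/100$, $k\ge1$ and $\eta>0$, there are $\eps>0$ and $d_1$ such that, if $d\ge d_1$, $|G|=\omega$ and $|G\triangle B|\le\eps\omega$, then after a translation of $G$ by at most $2/\sqrt d$,
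\begin{gather}
d\|u\|^2+\int_{\Sp\setminus Z}r_\theta^n\,d\theta\le C_0\D(G),\qquad d\|u-e^{\Delta/(kd)}u\|^2\le\frac{C_0}k\D(G),\label{eq:loc1}\\
d\|u_0\|^2+|Z|/d+V\le\eta\,\D(G).\label{eq:loc2}
\end{gather}
\end{proposition}

\begin{proof}
We fix a small number $\eta_1$. Then we choose $M\ge\max\{k,100\}$ large, $\eps$ small and $d$ large, in this order.

\emph{Step 1: the center.} Let $F(r)=\min\{2h,(1+h-r)_+\}$. The function $z\mapsto\int_GF(|x-z|)\,dx$ is $C^1$ and vanishes at infinity. Translate $G$ so that it is maximal at $0$. Its gradient vanishes there, which says that $u_1=0$.

For any set $G$ of volume $\omega$,
\[\int_BF-\int_GF=\int_{G\triangle B}\min\{|r-1|,h\}.\]
This quantity was at most $h\eps\omega$ before the translation, so it still is. Splitting at $|r-1|=\sqrt\eps h$ gives $|G\triangle B|\le2\sqrt\eps\,\omega$. Since $|B\cap B_1(z)|\le(1-|z|^2/4)_+^{d/2}\omega$, the translation has length at most $2/\sqrt d$. We also obtain
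\begin{equation}\label{eq:small}
\frac{\|u\|^2}{|\Sp|}\le\frac{4\sqrt\eps}\sigma h^2,\qquad d\|u_0\|^2=\frac1\omega\Big(\int_\Sp u\Big)^2\le\frac{V^2}\omega\le2\sqrt\eps\,V.
\end{equation}

By \eqref{eq:basic} and $|G|=|B|$,
\begin{equation}\label{eq:FJ}
\D(G)=\int_{\partial^*G}(1-\theta\cdot\nu)\,d\Hn-n\int_{G\triangle B}\Big|\frac1r-1\Big|\,dx.
\end{equation}
Split both integrals into their parts in $B_{1+h}$ and in its complement. This gives $\D(G)=(X_0-A_0)+(X_\infty-A_\infty)$. Write further $X_0=X_0'+2Q_0$, where
\[X_0'=\int_{\partial^*G\cap B_{1+h}}(1-|\theta\cdot\nu|)\,d\Hn,\qquad Q_0=\int_{\partial^*G\cap B_{1+h}}(\theta\cdot\nu)_-\,d\Hn.\]

\emph{Step 2: a Poincar\'e inequality.} Let $\zeta\in C^\infty(\Sp)$, and let $\mathcal A=\{|r-1|<h\}$. The field $Y=-r\nabla\zeta(\theta)$ is orthogonal to $\theta$ and has divergence $-\Delta\zeta(\theta)$. A radial cutoff does not create any further divergence, so
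\[\int_{\partial^*G\cap\mathcal A}Y\cdot\nu\,d\Hn=-\int_\Sp u\,\Delta\zeta.\]
Pointwise, $Y\cdot\nu\le1-|\theta\cdot\nu|+|Y|^2/2$. In $(1-h,1+h)$, a slice has at most one more right endpoint than left endpoints. Hence \eqref{eq:slice} gives
\[\int_{\partial^*G\cap\mathcal A}|Y|^2\,d\Hn\le e^{2\sigma}\|\nabla\zeta\|^2+C\|\nabla\zeta\|_\infty^2X_0.\]
Consequently,
\[-\int_\Sp u\,\Delta\zeta-\frac{e^{2\sigma}}2\|\nabla\zeta\|^2\le X_0'+C\|\nabla\zeta\|_\infty^2X_0.\]

Take $\zeta=e^{-2\sigma}(1-\Delta/(Md))^{-1}u$. This is allowed after smoothing by $e^{t\Delta}$ and letting $t\to0$. The resolvent is an average of the heat semigroup, so \eqref{eq:heat} gives $\|\nabla\zeta\|_\infty^2\le CM/d$. We find
\[\sum_l\frac{\mu_l}{1+\mu_l/(Md)}\|u_l\|^2\le2e^{2\sigma}X_0'+o(1)X_0.\]
Now use $u_1=0$, $\mu_2=2d$ and $(1-e^{-t})^2\le2t/(1+t)$. For $1\le j\le M$ we obtain
\begin{equation}\label{eq:poinc}
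d\|u-u_0\|^2\le1.05\,X_0'+o(1)X_0,\qquad d\|u-e^{\Delta/(jd)}u\|^2\le\frac5jX_0.
\end{equation}

\emph{Step 3: the exceptional directions.} By \eqref{eq:slice}, the directions whose slice has a left endpoint in $(1-h,1+h)$ have measure at most $2Q_0$. For every other $\theta\in Z$, the slice either contains this interval or misses it, so $|u(\theta)|\ge h/2$.

Put $u^*=e^{\Delta/(Md)}u$. The exponent $q$ in \eqref{eq:heat} is at least $2+1/M$. Chebyshev's inequality and \eqref{eq:small} give
\begin{align*}
|\{|u|\ge h/2\}|&\le|\{|u-u^*|\ge h/4\}|+|\{|u^*|\ge h/4\}|\\
&\le\frac{16}{h^2}\Big(\|u-u^*\|^2+\Big(\frac{64\sqrt\eps}\sigma\Big)^{\frac1{2M}}\|u\|^2\Big).
\end{align*}
By \eqref{eq:poinc}, \eqref{eq:small} and the order in which the parameters are chosen,
\begin{equation}\label{eq:Z}
|Z|/d\le\eta_1(X_0+V).
\end{equation}

\emph{Step 4: the inner part.} We estimate $A_0$ ray by ray. A direction in $Z$ contributes at most $2/d$. For $\theta\notin Z$, the interval between $1$ and $1+t$ contributes at most $\frac12e^{5\sigma}d\,u(\theta)^2$. The holes below $1-h$ contribute at most
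\[n\int_0^{r_\theta}r^{n-1}dr=r_\theta^n,\qquad\text{and}\qquad\int_{\Sp\setminus Z}r_\theta^n\,d\theta\le Q_0.\]
Therefore $A_0\le0.6X_0'+Q_0+C\eta_1(X_0+V)$. Since $X_0=X_0'+2Q_0$, we get the first of the bounds
\begin{equation}\label{eq:inner}
X_0-A_0\ge0.4X_0-C\eta_1(X_0+V),\qquad |B_{1-h}\setminus G|\le(|Z|+Q_0)/d.
\end{equation}
The second follows from the same description of the slices.

\emph{Step 5: the outer part.} Let $b=1+h$ and $\vartheta(r)=1-(b/r)^{n/2}$ for $r\ge b$. The map $x\mapsto\vartheta^{2/n}x$ is a diffeomorphism from $\{r>b\}$ onto $\R^d\setminus\{0\}$. It stretches tangential directions by $\vartheta^{2/n}$ and the radial direction by $\vartheta^{2/n-1}$. So its Jacobian is $\vartheta^{1+2/n}$. If $\nu=\nu_r\theta+\nu_\tau$ with $\nu_\tau\perp\theta$, its cofactor matrix sends $\nu$ to $\vartheta^2\nu_r\theta+\vartheta\nu_\tau$.

Let $G'$ be the image of $G\setminus\overline{B_b}$. It has finite perimeter, because a point is removable. By \eqref{eq:basic},
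\[P(G')-\int_{G'}\frac n{|x|}\,dx=\int_{\partial^*G\setminus\overline{B_b}}\Big(\sqrt{\vartheta^4\nu_r^2+\vartheta^2|\nu_\tau|^2}-\vartheta^2\nu_r\Big)d\Hn.\]
For $\nu_r\ge0$ the integrand equals $|\nu_\tau|^2/\big(\sqrt{\nu_r^2+|\nu_\tau|^2/\vartheta^2}+\nu_r\big)$, which is at most $1-\nu_r$. For $\nu_r<0$ it is at most $\vartheta(1-\nu_r)$. Thus
\begin{equation}\label{eq:out1}
P(G')-\int_{G\setminus B_b}\frac{n\vartheta}r\,dx\le X_\infty-2Q_\infty,\qquad Q_\infty:=\int_{\partial^*G\setminus B_b}(1-\vartheta)(\nu_r)_-\,d\Hn.
\end{equation}

Put $\ell=1/\eta_1$. We may assume $\ell\le d$ and $|G'|\le V\le e^{-\ell}\omega$. The isoperimetric inequality then gives $P(G')\ge(d+\ell)|G'|$. We use the two elementary bounds
\begin{gather*}
(d+\ell)\,\vartheta^{1+2/n}\ge(d+\ell)\Big(\vartheta+\frac2n\vartheta\log\vartheta\Big)\ge(d+\ell)\vartheta-2,\\
(1-\vartheta)\,n\Big(1-\frac1r\Big)\le\Big(\frac br\Big)^{n/2}n\log r\le\sigma+\frac2e\le1.
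\end{gather*}
They turn \eqref{eq:out1} into
\[X_\infty-A_\infty\ge2Q_\infty+\int_{G\setminus B_b}(\ell\vartheta-3)\,dx.\]
Let $V_1$ and $V_2$ be the volumes of the parts of $G\setminus B_b$ where $\vartheta\le1/2$ and $\vartheta>1/2$. If $\theta\notin Z$ contributes to $V_1$, its slice has a left endpoint $r\ge b$ with $\vartheta(r)\le1/2$. Each direction contributes at most $C/d$. Hence
\begin{equation}\label{eq:outer}
X_\infty-A_\infty\ge2Q_\infty+(\ell/2-3)V_2-3V_1,\qquad V_1\le C(|Z|+Q_\infty)/d.
\end{equation}

\emph{Step 6: conclusion.} By \eqref{eq:Z}, \eqref{eq:inner} and \eqref{eq:outer}, we have $V-V_2\le C\eta_1(X_0+Q_\infty+V_2)$ when $\eta_1$ is small. Adding the first inequalities in \eqref{eq:inner} and \eqref{eq:outer} gives
\[\D(G)\ge\frac14X_0+Q_\infty+\frac{V_2}{4\eta_1}.\]
In particular $X_0\le4\D(G)$ and $V\le C\eta_1\D(G)$. Now \eqref{eq:loc1} and \eqref{eq:loc2} follow from \eqref{eq:small}, \eqref{eq:poinc} and \eqref{eq:Z}.
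\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Normalize $|E|=\omega$, so that $d\,D(E)=\D(E)/\omega$. Take $\eps$ and $d_1$ from Proposition \ref{prop:local} with $\sigma=1/100$ and $k=\eta=1$. For $d<d_1$ the result is in \cite{FuMP}, so let $d\ge d_1$.

If $\alpha(E)\le\eps$, then after a translation
\[|E\triangle B|\le V+C|Z|/d+|\Sp|^{1/2}\|u\|\le C\D(E)+C\sqrt{\omega\D(E)}.\]
As $\alpha\le2$, this gives $\alpha(E)^2\le C\D(E)/\omega$.

Now suppose $\alpha(E)>\eps$. When a half-space $H$ is translated, $E^H$ varies continuously in $L^1$. Also $|E^H\triangle E|\le2|E\setminus H|$, which tends to $0$ as $H$ exhausts $\R^d$. So $E$ is joined to each of its polarizations by a continuous path of sets of volume $\omega$ and perimeter at most $P(E)$.

Iterating, we get such a path from $E$ to a set of asymmetry less than $\eps$. Some set $E'$ on the path has $\alpha(E')=\eps$. Then $\D(E)\ge\D(E')\ge\eps^2\omega/C$, and the claim follows from $\alpha(E)\le2$.
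\end{proof}

\section{Filling the cavity}\label{sec:fill}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:fill}
Let $\Lambda\ge1$ and $L_0>0$. For all large $d$ and all $d/\Lambda\le\kappa\le\Lambda d$, the following holds. Suppose that $|E|=\omega$ and
\begin{equation}\label{eq:hyp}
P(E)+\kappa\T_{L_1}(E)\le P(B)+\kappa\T_{L_1}(B)\qquad\text{for some }L_1\in[L_0,\infty].
\end{equation}
Then $E=G\setminus K$ for sets $K\subseteq G$ of finite perimeter with $|K|\le\omega$ and, with $a=\rad(G)$,
\begin{equation}\label{eq:fill}
I_L(E)\ge I_L(B_a)+I_L(K)+\tfrac12\D(G)\qquad\text{for every }L\in[L_0,\infty).
\end{equation}
\end{theorem}

We first treat sets without deep holes.

\begin{proposition}\label{prop:bend}
Let $\eta>0$, and let $\delta>0$ be small enough in terms of $p$ and $\eta$. There are $\eps>0$ and $d_2$ with the following property. Suppose $d\ge d_2$, $|G|=\omega$, $|G\triangle B|\le\eps\omega$ and $B_{1-3\delta}\subseteq G$. Then
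\begin{equation}\label{eq:holes}
|B_{1-\delta/2}\setminus G|\le\frac\delta{16}\D(G).
\end{equation}
Moreover, for each $L>0$ there is an $L$-admissible pair $(f,g)$ with $f\le6p\delta$ outside $B_{1-3\delta}$ and
\[\Val(f,g;G)\ge\T_L(B)-\frac\eta d\,\D(G).\]
\end{proposition}

\begin{proof}
Choose $k$ large in terms of $p$ and $\eta$, then $\sigma$ small in terms of $k$. Apply Proposition \ref{prop:local} with a number $\eta'\le\delta/16$ in place of $\eta$. For large $d$ the translation is shorter than $\delta/4$. So \eqref{eq:holes} follows from $V\le\eta'\D(G)$. In the new coordinates $G\supseteq B_{1-4\delta}$, and it suffices to bound $f$ outside $B_{1-4\delta}$.

\emph{Step 1: the pair.} Let $\tau=1/(kd)$ and $w=e^{\tau\Delta}u-u_0$. Define $v$ by $(1+v)^d=1+dw$, and let $\Omega=\{r<1+v(\theta)\}$. Then $|v|\le5h$. Since $w$ has mean zero, $|\Omega|=\omega$.

Rotation fields commute with $\Delta$, and their orbits include all great circles. Applying the gradient bound in \eqref{eq:heat} twice therefore bounds the operator norm of $\nabla^2w$ by $\|u\|_\infty/\tau$. Hence
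\begin{equation}\label{eq:v1}
\Lip(v)^2\le\frac{C\sigma^2k}d,\qquad \|\nabla^2v\|_{\mathrm{op},\infty}\le C\sigma k,\qquad \|\nabla v\|^2\le Ckd\|u\|^2.
\end{equation}
Next, $|u_l|^2\le N_l\|u_l\|^2/|\Sp|$ pointwise, and $\sum_lN_le^{-\tau\mu_l}\le\sum_lN_le^{-l/(2k)}\le(4k)^d$. So $\|e^{\tau\Delta/2}u\|_\infty^2\le(4k)^d\|u\|^2/|\Sp|$, and \eqref{eq:heat} gives
\begin{equation}\label{eq:v2}
\Lip(v)^2\le Ckd\,(4k)^d\,\|u\|^2/|\Sp|.
\end{equation}

Let $U=(1-\dist(\cdot,\partial\Omega))_+$ in $\Omega$, and $U=1+\dist(\cdot,\partial\Omega)$ outside $\Omega$. Take $\psi,\varphi$ from Lemma \ref{lem:ball}, and set $f=\psi(U)$ and $g=\varphi(U)$. Since $U$ is $1$-Lipschitz, the pair is $L$-admissible. Outside $B_{1-4\delta}$ we have $U\ge1-5\delta$, so $f\le1/d+5p\delta\le6p\delta$.

\emph{Step 2: the value on $\Omega$.} Let $x=r\theta$ and $t=|r-1-v(\theta)|$. Let $y=(1+v(\theta'))\theta'\in\partial\Omega$, and let $\chi$ be the angle between $\theta$ and $\theta'$. Then
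\[|x-y|^2=(r-1-v(\theta'))^2+r(1+v(\theta'))|\theta-\theta'|^2\ge t^2-2t|v(\theta')-v(\theta)|+\frac r3\chi^2.\]
We bound $|v(\theta')-v(\theta)|$ either by $\Lip(v)\chi$ or by $|\nabla v(\theta)|\chi+C\sigma k\chi^2$, and minimize in $\chi$. If $\sigma k^2$ is small, this gives
\begin{align*}
\dist(x,\partial\Omega)&\ge t\big(1-3\Lip(v)^2/r\big)&&\text{for all }x\ne0,\\
\dist(x,\partial\Omega)&\ge t\big(1-6|\nabla v(\theta)|^2/r\big)&&\text{if }r\ge1/(8k)\text{ and }t\le2.
\end{align*}
In particular $g(x)=0$ when $x\notin\Omega$ and $t>2/d$.

Extend $\psi$ by a constant to negative arguments, and define
\[F(v):=\int_{-\infty}^1\psi(y)(y+v)_+^n\,dy-\int_1^\infty\varphi(y)(y+v)^n\,dy.\]
If the distance to $\partial\Omega$ were exactly $t$, the value on $\Omega$ would be $\int_\Sp F(v(\theta))\,d\theta$. We estimate the loss with the first distance bound for $r<1/(8k)$ and the second elsewhere. Since $\psi$ and $\varphi$ are nonincreasing and $p$-Lipschitz,
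\[\Val(f,g;\Omega)\ge\int_\Sp F(v)-\frac C{d^2}\|\nabla v\|^2-C|\Sp|(8k)^{-n}\Lip(v)^2.\]
By \eqref{eq:v1} and \eqref{eq:v2}, the last two terms are $o(1)\|u\|^2$.

As a function of $w=((1+v)^d-1)/d$, the quantity $F(v)$ has second derivative $(1+v)^{-2n}\big(F''-nF'/(1+v)\big)$. By Lemma \ref{lem:ball}(b), its absolute value is at most
\[C\int_{-v}^{1+1/d}\Big(|1-y|+\frac1d\Big)\,n\,(1+n|1-y|)\,(y+v)^{n-2}\,dy\le\frac Cd.\]
We have $\int_\Sp w=0$ and $|\Sp|F(0)=\T_L(B)$. Using \eqref{eq:loc1}, we conclude that
\begin{equation}\label{eq:valO}
\Val(f,g;\Omega)\ge\T_L(B)-o(1)\|u\|^2\ge\T_L(B)-o(1)\,\D(G)/d.
\end{equation}

\emph{Step 3: from $\Omega$ to $G$.} Put $\Theta=\psi+\varphi$. Since $|G|=|\Omega|$,
\[\Val(f,g;\Omega)-\Val(f,g;G)\le\int_{G\triangle\Omega}|\Theta(U)-\Theta(1)|\,dx.\]
The integrand is at most $2p|r-1-v(\theta)|$. Outside $\Omega$ it is also at most $\Theta(1)\le C/d$. So $G\setminus(\Omega\cup B_{1+h})$ contributes at most $CV/d$, and we estimate the rest ray by ray.

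A direction in $Z$ contributes at most $C/d^2$. For $\theta\notin Z$, what remains of $G\triangle\Omega$ lies in two sets. One is an interval of length at most $2|u-w|$ with an endpoint at $1+v$. The other consists of the holes in $(1-4\delta,r_\theta)$. They contribute at most $C(u-w)^2+C\delta r_\theta^n/d$. By \eqref{eq:loc1} and \eqref{eq:loc2},
\[\Val(f,g;\Omega)-\Val(f,g;G)\le\frac Cd\Big(\frac1k+\delta+\eta'\Big)\D(G),\]
where $C$ depends only on $p$. With \eqref{eq:valO}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
By \eqref{eq:hyp} and \eqref{eq:TB},
\[\D(E)\le\kappa\big(\T(B)-\T_{L_0}(E)\big)\le C\Lambda d^{1-p}\omega.\]
For $p>1$ this is $o(1)\omega$. For $p=1$ it shows $D(E)\to0$, and then the first inequality and Lemma \ref{lem:rough} give $\D(E)=o(1)\omega$ as well. By Theorem \ref{thm:iso} we may translate $E$ so that $|E\triangle B|=o(1)\omega$.

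Let $\eta=1/(8\Lambda)$, and fix $\delta\le L_0/(24p)$ as in Proposition \ref{prop:bend}. By the coarea formula there is $R\in(1-2\delta,1-\delta)$ for which \eqref{eq:cut} holds and
\[m:=\Hn(\partial B_R\setminus E)\le\delta^{-1}\,|(B_{1-\delta}\setminus B_{1-2\delta})\setminus E|.\]
Set $G=E\cup B_R$ and $K=B_R\setminus E$. Then $1\le a^d\le1+(1-\delta)^d$. So Proposition \ref{prop:bend} applies to $G/a$ for large $d$, with $L/a^p$ in place of $L$.

Scaling back, we get $|B_{1-\delta}\setminus G|\le\delta\D(G)/8$, and hence
\begin{equation}\label{eq:mouth}
2m\le\frac14\D(G)+\frac2\delta|K\setminus B_{1-2\delta}|.
\end{equation}
We also get an $L$-admissible pair with $f\le12p\delta\le L_0/2$ outside $B_{1-2\delta}$, whose value on $G$ is at least $\T_L(B_a)-2\eta\D(G)/d$. By Lemma \ref{lem:split},
\[\Pi_L(E)\le\Pi_L(B_a)+\Pi_L(K)+\frac{2\eta}d\D(G)-\frac{L_0}2|K\setminus B_{1-2\delta}|.\]
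By \eqref{eq:cut}, $P(E)=P(B_a)+\D(G)+P(K)-2m$. For large $d$ we have $\kappa L_0/2\ge2/\delta$, and also $2\eta\kappa/d\le1/4$. Combining these facts with \eqref{eq:mouth} gives \eqref{eq:fill}.
\end{proof}

\section{Minimizers in high dimensions}\label{sec:min}

We now prove Theorem \ref{thm:J}, and then Theorem \ref{thm:main}. The first step is to show that balls minimize $I_L$ when $L$ is too small for a cavity to be profitable. We will use that, if $a^d=1+|K|/\omega\le2$ and $r=\rad(K)>0$, then
\begin{equation}\label{eq:crude}
P(B_a)\ge P(B)+(d-2)|K|,\qquad I_L(K)\ge\Big(\frac dr-\kappa L\Big)|K|.
\end{equation}

\begin{proposition}\label{prop:nocav}
Let $\Lambda\ge1$ and $L_0,c>0$. For all large $d$ the following holds. If $d/\Lambda\le\kappa\le\Lambda d$, $L\ge L_0$ and $\kappa L\le(1-c)d$, then $I_L(E)\ge I_L(B)$ whenever $|E|=\omega$. Equality holds only for balls.
\end{proposition}

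\begin{proof}
Suppose $I_L(E)\le I_L(B)$. This is \eqref{eq:hyp} with $L_1=L$, so Theorem \ref{thm:fill} applies. By \eqref{eq:scale}, $\Pi_L(B_a)\le\Pi_L(B)+L|K|$. With \eqref{eq:fill} and \eqref{eq:crude} we get
\[0\ge I_L(E)-I_L(B)\ge(2d-2-2\kappa L)|K|+\tfrac12\D(G).\]
For $d>1/c$ this forces $|K|=0$ and $\D(G)=0$. So $E$ is a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:J}]
Here constants may depend on $\Lambda$. Assume first that $d\le\kappa\le\Lambda d$. Since $J_\kappa(E)\le J_\kappa(B)$, Theorem \ref{thm:fill} applies with $L_0=1/(2\Lambda)$ and $L_1=\infty$. For every $L\ge L_0$,
\begin{equation}\label{eq:key}
J_\kappa(E)\ge\kappa L\omega+I_L(E)\ge\kappa L\omega+I_L(B_a)+I_L(K)+\tfrac12\D(G).
\end{equation}
If $|K|=0$, a large $L$ gives $J_\kappa(E)\ge J_\kappa(B)+\frac12\D(E)$, so $E$ is a ball. From now on let $r=\rad(K)\in(0,1]$ and $L=\max\{L(r),L_0\}$.

\emph{Step 1: the size of the cavity.} We have
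\[\kappa L\omega+I_L(B_a)=P(B_a)+\kappa\T_L(B_a)-\kappa L|K|.\]
By \eqref{eq:sh2} and the monotonicity of $\T_L$ in $L$, $\T_L(B_a)\ge\T(B)-C|K|/d$. So \eqref{eq:key} and \eqref{eq:crude} give
\[0\ge J_\kappa(E)-J_\kappa(B)\ge d|B_r|\Big(1+\frac1r-\frac{2\kappa L}d-\frac Cd\Big).\]
The bracket is positive if $L=L_0$. Hence $L=L(r)$, and
\begin{equation}\label{eq:lowG}
0\ge J_\kappa(E)-J_\kappa(B)\ge d|B_r|\big(\Gamma(r)-C/d\big).
\end{equation}
Thus $\Gamma(r)\le C/d$. This confines $r$ to an interval $[c,1-c]$, with $c=c(p,\Lambda)>0$.

We claim that $\Gamma(r)\ge-c/4$. If not, then $\Gamma(r')\le-c/8$ at $r'=r+c'\le1$, for some $c'=c'(p,\Lambda)>0$. The ratio $|B_{r'}|/|B_r|$ is exponentially large in $d$. So \eqref{eq:Gamma} and \eqref{eq:lowG} give, for large $d$,
\[J_\kappa(S_{r'})-J_\kappa(B)\le-\frac c{16}\,d|B_{r'}|<-(2\Lambda+1)\,d|B_r|\le J_\kappa(E)-J_\kappa(B).\]
This contradicts the assumption on $E$. The claim implies
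\[\kappa Lr\le\frac d2\Big(1+r+\frac c2\Big)\le\Big(1-\frac c4\Big)d.\]

\emph{Step 2: the shape of the cavity.} Apply Proposition \ref{prop:nocav} to $K/r$, with the parameters $\kappa r^{p+1}\in[c^{p+1}d,\Lambda d]$ and $L/r^p\ge L_0$. Their product is $\kappa Lr$, so the hypotheses hold. Scaling back gives $I_L(K)\ge I_L(B_r)$, with equality only if $K$ is a ball. By \eqref{eq:key} and \eqref{eq:sh1},
\[J_\kappa(E)\ge J_\kappa(S_r)+\big(I_L(K)-I_L(B_r)\big)+\tfrac12\D(G).\]
Since $J_\kappa(E)\le J_\kappa(S_r)$, both $G$ and $K$ are balls, and $\T(E)=\T(S_r)$. By the last part of Lemma \ref{lem:shell}, they are concentric.

\emph{Step 3: small $\kappa$.} For $\kappa=d$ we have $\Gamma(r)\ge1/r+2r-1>1$. So by \eqref{eq:Gamma} and the case just treated, balls are the only minimizers of $J_d$. For $\kappa<d$, the energy $J_\kappa$ is a convex combination of $J_d$ and $P$. Balls are again its only minimizers.
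\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work with \eqref{eq:resc}.

(a) Let $|E|=\omega$ and $\mathcal E(E)\le\min_{0\le r\le1}\mathcal E(S_r)$. The minimum exists because $r\mapsto\mathcal E(S_r)$ is continuous. Comparison with $B$ gives $\D(E)\le C\Lambda\omega$, so $D(E)=o(1)$. Lemma \ref{lem:rough} and H\"older's inequality then give $\T(E)\ge\omega d^{-p}$ for large $d$. Hence
\[\kappa:=\frac{\lambda\ell_d^2}p\big(\T(E)/\omega\big)^{1/p-1}\le C\Lambda d.\]
By the concavity of $t\mapsto t^{1/p}$,
\[0\le\mathcal E(S_r)-\mathcal E(E)\le J_\kappa(S_r)-J_\kappa(E)\qquad\text{for all }r\in[0,1].\]
Theorem \ref{thm:J} shows that $E$ is a translate of some $S_r$. So the infimum of $\mathcal E$ equals $\min_r\mathcal E(S_r)$, and only balls and shells attain it.

\emph{The asymptotics.} Suppose $\T(S_r)<\T(B)$, and let $\lambda(r)$ be the value of $\lambda$ at which $\mathcal E(S_r)=\mathcal E(B)$. Then $\lambda_*=\inf_r\lambda(r)$. Write
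\[\T(B)^{1/p}-\T(S_r)^{1/p}=\frac{\xi_r}p\,\T(B)^{1/p-1}\big(\T(B)-\T(S_r)\big).\]
Here $1\le\xi_r\le p$. By \eqref{eq:TB} and \eqref{eq:sh3}, $\xi_r\to1$ uniformly for $r$ bounded away from $1$. Using \eqref{eq:sh3} again,
\[\frac{\lambda(r)\,\ell_d^2}{p\,d}\Big(\frac{\T(B)}\omega\Big)^{1/p-1}=\frac1{\xi_r}\cdot\frac{1+1/r+O(1/d)}{2(1-r)^p+O(1/d)}.\]
The right side is large near $r=0$ and near $r=1$. On compact subsets of $(0,1)$ it converges uniformly to $(1+r)/(2r(1-r)^p)$. So for large $d$ the infimum is attained,the minimizing $r$ tend to $r_p$, and the minimum of the right side tends to $\kappa_p$. The limit of $d^{p-1}\lambda_*$ now follows from \eqref{eq:TB} and $\ell_d^2\sim d/(2\pi e)$. The outer radius of $S_r$ tends to $1$, so the ratio of the radii tends to $r_p$.

(b) By the limit just computed, we may enlarge $\Lambda$ so that (a) covers all $\lambda\le\lambda_*$. For $\lambda<\lambda_*$ the ball has strictly less energy than every $S_r$ with $r>0$. For $\lambda=\lambda_*$ it ties with each shell that attains \eqref{eq:lstar}, and no shell does better. For $\lambda>\lambda_*$ such a shell has strictly less energy than the ball.
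\end{proof}

\end{document}
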